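\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,esint,enumitem}
\usepackage{hyperref}
\usepackage[noabbrev,capitalize]{cleveref}

\setenumerate{label=(\roman*)}

\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\dvol}{dV}

\newcommand{\defn}[1]{{\boldmath\bfseries#1}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\mE}{\mathcal{E}}
\newcommand{\mH}{\mathcal{H}}
\newcommand{\mQ}{\mathcal{Q}}
\newcommand{\kD}{\mathfrak{D}}
\newcommand{\cDelta}{\widetilde{\Delta}}
\newcommand{\cD}{\widetilde{D}}
\newcommand{\cQ}{\widetilde{Q}}
\newcommand{\cu}{\widetilde{u}}
\newcommand{\hU}{\widehat{U}}
\newcommand{\hV}{\widehat{V}}
\newcommand{\lv}{\lvert}
\newcommand{\rv}{\rvert}
\newcommand{\lV}{\lVert}
\newcommand{\rV}{\rVert}
\newcommand{\HS}{\mathrm{HS}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
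\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Sharp inequalities for polydifferential operators]{Sharp inequalities for conformally covariant polydifferential operators via the Fourier transform}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
 We find the sharp constant and all extremals in the Sobolev estimate for conformally covariant polydifferential operators on the sphere with negative weights and nonnegative symbol.
 The result holds in every rank and order.
 It covers the Ovsienko--Redou operators and an open cone of the tridifferential operators of Case and Cieslak, and its simplest case is the sharp multiplication theorem for homogeneous Sobolev spaces.
 We deduce sharp comparisons between total $Q$-curvatures of different orders, and we show that round metrics are the only minimizers of $\sum_{j\geq1}\lambda_j^{-2}$ among metrics of given area on $S^2$.
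\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

The sharp Sobolev inequalities of Lieb~\cite{Lieb1983} and Beckner~\cite{Beckner1993} are the basic analytic facts about the GJMS operators~\cite{GJMS1992} on the round sphere.
They compare the quadratic form of such an operator with a critical Lebesgue norm, and they identify the extremals as the conformal images of the constants.
Lieb's proof combines conformal invariance with symmetric decreasing rearrangement (cf.\ \cite{CarlenLoss1990}).
Frank and Lieb~\cite{FrankLieb2012} later gave a proof based on the second variation.

The multilinear counterparts of the GJMS operators are the conformally covariant polydifferential operators.
Large families of these are now known, including the bidifferential operators of Ovsienko and Redou~\cite{OvsienkoRedou2003}, their curved versions~\cite{CaseLinYuan2023}, and the tridifferential operators of Case and Cieslak~\cite{CaseCieslak2025}.
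They are studied largely for the sake of the associated variational problems~\cite{CaseLinYuan2022,Case2026}, but few sharp inequalities are available.
The Frank--Lieb argument has been carried out for the $\sigma_2$-operator~\cite{Case2021} and for the Ovsienko--Redou operators of orders two and four~\cite{CaseLinYuan2023}.
By rearrangement, Frank, Ge, Wang, and Wei~\cite{FrankGeWangWei2026} recently obtained a sharp upper bound for the total scalar curvature in terms of the total fourth-order $Q$-curvature.
In each of these results the nonlinear expression has order at most four.

In this paper we prove a sharp inequality which holds in all ranks and orders.
It bounds the Dirichlet form of a polydifferential operator by the GJMS energies of its arguments:

\begin{theorem}
 \label{main}
 Fix integers $n \geq 1$, $r \geq 3$, and $k \geq 0$, and let $a_1,\dotsc,a_r>0$ satisfy $a_1+\dotsm+a_r=n-2k$.
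 Let
 \begin{equation*}
  D \colon \mE[-a_2] \otimes \dotsm \otimes \mE[-a_r] \to \mE[a_1-n]
 \end{equation*}
 be a nonzero conformally covariant polydifferential operator on $S^n$ with nonnegative symbol.
 Then
 \begin{equation}
  \label{eqn:main}
  \left| \fint_{S^n} u_1 D(u_2 \otimes \dotsm \otimes u_r) \right| \leq D(1 \otimes \dotsm \otimes 1) \prod_{j=1}^r \lV u_j \rV_{a_j}
 \end{equation}
 for all $u_j \in \mH_{a_j}$.
 If no $u_j$ is zero, then equality holds if and only if there are constants $c_j$ and a point $\zeta \in \bR^{n+1}$, $\lv\zeta\rv<1$, such that
 \begin{equation}
  \label{eqn:bubbles}
  u_j(y) = c_j(1-\zeta\cdot y)^{-a_j}, \qquad j \in \{1,\dotsc,r\} .
 \end{equation}
\end{theorem}

Here $\mE[w]$ is the space of conformal densities of weight $w$, the symbol of $D$ is computed in stereographic coordinates, and $\fint$ is the average with respect to the round metric $g_0$.
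For $0<a<n$ we set
\begin{equation}
 \label{eqn:norm}
 \lV u \rV_a^2 := \sum_{d=0}^\infty \frac{(n-a)_d}{(a)_d} \fint_{S^n} (\Pi_d u)^2 ,
\end{equation}
where $\Pi_d$ is the projection onto spherical harmonics of degree $d$ and $(a)_d := a(a+1)\dotsm(a+d-1)$.
This is the quadratic form of the (fractional) GJMS operator $P_{n-2a}$, normalized so that $\lV 1 \rV_a=1$.
It is a norm on the real Sobolev space $\mH_a := H^{n/2-a}(S^n)$, and the left-hand side of Inequality~\eqref{eqn:main} is extended to these spaces by continuity.
Precise definitions are in \cref{sec:bg}.

The proof of \cref{main} has two steps.
First, replacing the Fourier transform of each $u_j$ by its modulus preserves the norms and does not decrease the left-hand side.
This implies that extremals exist, and that each extremal is even about some point of $\bR^n$.
This device has been used to prove the symmetry of ground states by Lenzmann and Sok~\cite{LenzmannSok2021} and by Bugiera, Lenzmann, and Sok~\cite{BugieraLenzmannSok2022}.
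Second, conformal invariance lets us apply the first step with any point of $S^n$ at infinity.
We show that the resulting point reflections generate a transitive group.
Using conformal invariance to upgrade a Euclidean symmetry goes back to Lieb~\cite{Lieb1983}.
The new observation is that evenness suffices.
Radial monotonicity is never needed, and this is why the order of $D$ can be arbitrary.

Some assumption on the symbol is necessary.
For example, when $k=2$ and $r=4$ there are two independent operators with equal weights~\cite{CaseCieslak2025}, so there is a nonzero operator which annihilates $1\otimes1\otimes1$.
However, the assumption is well suited to operators built from the ambient Laplacian $\cDelta$.
Write $\binom{k}{\alpha}$ for the multinomial coefficient of a multi-index $\alpha$ with $\lv\alpha\rv=k$.

\begin{theorem}
 \label{examples}
 Fix integers $r \geq 3$ and $n>2k\geq2$.
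 Set $a := \frac{n-2k}{r}$ and $s := \frac{n}{2}-a$.
 \Cref{main} applies, with $a_1=\dotsm=a_r=a$, to the following operators:
 \begin{enumerate}
  \item The operator induced by
  \begin{equation}
   \label{eqn:rank-r}
   \cD(\cu_2 \otimes \dotsm \otimes \cu_r) := \sum_{\lv\alpha\rv=k} \binom{k}{\alpha} \biggl( \prod_{j=1}^r \Gamma(s-\alpha_j) \biggr) \cDelta^{\alpha_1} \biggl( \prod_{j=2}^r \cDelta^{\alpha_j}\cu_j \biggr) .
  \end{equation}
  For $r=3$ this is a multiple of the Ovsienko--Redou operator of order $2k$.
  \item For $r=4$, the Case--Cieslak operator induced by
  \begin{equation}
   \label{eqn:rank-4}
   \cD(\cu_2 \otimes \cu_3 \otimes \cu_4) := \sum_{\lv\alpha\rv=k} \binom{k}{\alpha} A_\alpha \cDelta^{\alpha_1} \Bigl( \cDelta^{\alpha_2}\bigl( \cDelta^{\alpha_3}\cu_2 \cdot \cDelta^{\alpha_4}\cu_3 \bigr) \cdot \cDelta^{\alpha_5}\cu_4 \Bigr) ,
  \end{equation}
  where $A \neq 0$ is any nonnegative solution of the relations~\eqref{eqn:recurrence}.
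 \end{enumerate}
 Moreover, for each $z>0$ the positive function
 \begin{equation}
  \label{eqn:explicit}
  A_\alpha^{(z)} := (z)_{\alpha_1+\alpha_5}(z)_{\alpha_3+\alpha_4} \prod_{j\neq2}\Gamma(s-\alpha_j)
 \end{equation}
 solves~\eqref{eqn:recurrence}, and these functions span the $(k+1)$-dimensional space of solutions.
\end{theorem}

We emphasize that Inequality~\eqref{eqn:main} is an upper bound.
We do not compute the Yamabe constants of these operators~\cite{Case2026}, which concern lower bounds by a Lebesgue norm.

\Cref{main} has content even when $k=0$ and $D$ is the pointwise product.
In that case it gives the optimal form of the classical multiplication theorem~\cite[Chapter~2]{BahouriCheminDanchin2011} for the spaces $\dot H^s(\bR^n)$, normed by $\lV \Delta^{s/2}U \rV_{L^2}$:

\begin{theorem}
 \label{product}
 Fix an integer $n \geq 1$ and let $s,t<n/2$ satisfy $s+t>0$.
 Then
 \begin{equation*}
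  \lV UV \rV_{\dot H^{s+t-n/2}}^2 \leq \frac{\Gamma(s+t)\,\Gamma\bigl(\frac n2-s\bigr)\Gamma\bigl(\frac n2-t\bigr)}{\lv S^n\rv\,\Gamma(n-s-t)\,\Gamma\bigl(\frac n2+s\bigr)\Gamma\bigl(\frac n2+t\bigr)} \lV U \rV_{\dot H^s}^2 \lV V \rV_{\dot H^t}^2
 \end{equation*}
 for all real-valued $U \in \dot H^s(\bR^n)$ and $V \in \dot H^t(\bR^n)$.
 If $U,V\neq0$, then equality holds if and only if $U$ and $V$ are multiples of $(\lambda^2+\lv x-x_0\rv^2)^{s-n/2}$ and $(\lambda^2+\lv x-x_0\rv^2)^{t-n/2}$, respectively, for some $\lambda>0$ and $x_0\in\bR^n$.
\end{theorem}

When $s,t\geq0$ and $s+t\leq n/2$, this follows from H\"older's inequality and Lieb's theorem.
We are not aware of an earlier determination of the constant outside of that range, though boundedness is well known, also in the language of complementary series~\cite{Zhang2017}.
One consequence is that the Birman--Schwinger criterion for the absence of bound states on $\bR^3$ can be made sharp;
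see \cref{rk:rollnik}.

We give two geometric applications.
Let $g=e^{2\phi}g_0$ be a smooth metric on $S^n$.
We call $g$ \defn{round} if it is a constant multiple of the pullback of $g_0$ by a M\"obius transformation.
For real $k \in [0,n/2)$, set
\begin{equation*}
 \mQ_k(g) := \bigl\lV e^{(n/2-k)\phi} \bigr\rV_{n/2-k}^2 .
\end{equation*}
Thus $\mQ_0(g)=\Vol(g)/\Vol(g_0)$, and for $k>0$ the number $\mQ_k(g)$ is the total $Q$-curvature of order $2k$ of $g$ divided by that of $g_0$.

\begin{theorem}
 \label{q-curvature}
 Let $g=e^{2\phi}g_0$ and let $\ell \in [0,n/2)$.
 \begin{enumerate}
  \item If $k \in (\ell,n/2)$ and $\frac{n-2\ell}{n-2k}$ is an integer, then
  \begin{equation*}
   \mQ_\ell(g)^{\frac{1}{n-2\ell}} \leq \mQ_k(g)^{\frac{1}{n-2k}} .
  \end{equation*}
  \item It holds that
  \begin{equation*}
   \frac{1}{n-2\ell}\log \mQ_\ell(g) \leq \fint_{S^n} \left( \phi + \frac{\phi P_n\phi}{2(n-1)!} \right) .
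  \end{equation*}
 \end{enumerate}
 In each case, equality holds if and only if $g$ is round.
\end{theorem}

These are analogues for the $Q$-curvatures of the Guan--Wang inequalities~\cite{GuanWang2004} for the $\sigma_k$-curvatures, and they need no cone condition.
For $\ell=0$ they reduce to inequalities of Lieb and Beckner.
For $(k,\ell)=(2,1)$, Frank, Ge, Wang, and Wei~\cite{FrankGeWangWei2026} proved~(i) without the integrality assumption.
That assumption says that $\mQ_\ell$ is the energy of a multilinear form in the conformal factor used for $\mQ_k$.
It cannot be dropped in general;
see \cref{rk:integrality}.

\begin{theorem}
 \label{spectral}
 Fix an integer $n \geq 2$ and let $n/4<s\leq n/2$.
 Given $g=e^{2\phi}g_0$, let $\lambda_0\leq\lambda_1\leq\dotsm$ be the eigenvalues of $P_{2s}^g$, repeated according to multiplicity.
 \begin{enumerate}
  \item If $s<n/2$, then $\sum_{j\geq0}(\lambda_0/\lambda_j)^2$ is minimized exactly by the round metrics.
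  \item If $s=n/2$, then $\Vol(g)^{-2}\sum_{j\geq1}\lambda_j^{-2}$ is minimized exactly by the round metrics.
 \end{enumerate}
 In particular, the nonzero eigenvalues of the Laplacian of any metric on $S^2$ satisfy
 \begin{equation}
  \label{eqn:s2}
  \sum_{j=1}^\infty \frac{1}{\lambda_j^2} \geq \left( \frac{\Area}{4\pi} \right)^2 ,
 \end{equation}
 with equality if and only if the curvature is constant.
\end{theorem}

For comparison, Hersch~\cite{Hersch1970} proved the analogue of Inequality~\eqref{eqn:s2} for $\lambda_1^{-1}+\lambda_2^{-1}+\lambda_3^{-1}$.
Morpurgo proved its analogue for the regularized sum of all $\lambda_j^{-1}$~\cite{Morpurgo1996a}, and studied the local extremality of the round metric for the heat trace~\cite{Morpurgo1996b}.

The remaining sections are arranged as follows:

In \cref{sec:bg} we describe densities and polydifferential operators on the sphere in stereographic coordinates.

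In \cref{sec:main} we prove \cref{main}.

In \cref{sec:examples} we prove \cref{examples,product}.

In \cref{sec:applications} we prove \cref{q-curvature,spectral}.

\section{Operators on the conformal sphere}
\label{sec:bg}

In this section we fix notation and recall some standard facts;
see~\cite{Lieb1983,Beckner1993,Branson1995} for details.
Functions and distributions on $S^n$ are real-valued, the Laplacian $\Delta$ is nonnegative, and $\hU(\xi) := \int e^{-ix\cdot\xi}U(x)\,dx$.

Let $\Conf(S^n)$ be the M\"obius group;
i.e.\ the isometry group of hyperbolic $(n+1)$-space, acting on its boundary.
The space $\mE[-a]$ of \defn{conformal densities} of weight $-a$ is $C^\infty(S^n)$ with the right action
\begin{equation*}
 u \cdot \Phi := \lv J_\Phi \rv^{a/n}\,\Phi^\ast u ,
\end{equation*}
where $J_\Phi$ is the Jacobian determinant of $\Phi$.
The functions $\lv J_\Phi\rv^{1/n}$ are exactly the functions $(1-\lv\zeta\rv^2)^{1/2}(1-\zeta\cdot y)^{-1}$ with $\lv\zeta\rv<1$.
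Hence the tuples~\eqref{eqn:bubbles} are the images of constant tuples under $\Conf(S^n)$.

A \defn{chart at $p \in S^n$} is a stereographic projection $S^n\setminus\{p\}\to\bR^n$.
In a chart, $g_0=\Omega^2dx^2$ with $\Omega := 2/(1+\lv x\rv^2)$.
The \defn{flat representative} of $u \in \mE[-a]$ is $U := \Omega^au$;
we always denote it by the corresponding capital letter.
Similarities of $\bR^n$ extend to elements of $\Conf(S^n)$.
Isometries act on $U$ by composition, and the dilation $\delta_t(x):=tx$ sends $U$ to $t^aU(t\,\cdot)$.
The \defn{point reflection} $x \mapsto 2x_0-x$ fixes $p$.
In the coordinate $x/\lv x\rv^2$ one sees that its differential at $p$ is minus the identity.

Let $0\leq a<n$ and $s:=n/2-a$.
The operator $P_{2s}$ acts on spherical harmonics of degree $d$ as multiplication by $\Gamma(d+n-a)/\Gamma(d+a)$, and for $g=e^{2\phi}g_0$ one sets $P_{2s}^g := e^{(a-n)\phi} \circ P_{2s} \circ e^{a\phi}$.
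If $a>0$, then $\Conf(S^n)$ acts strongly continuously and isometrically on $\mH_a$, and
\begin{equation}
 \label{eqn:flat-norm}
 \lv S^n\rv\frac{\Gamma(n-a)}{\Gamma(a)} \lV u \rV_a^2 = \int_{S^n} uP_{2s}u \dvol_{g_0} = \frac{1}{(2\pi)^n}\int_{\bR^n} \lv\xi\rv^{n-2a}\lv\hU\rv^2\,d\xi .
\end{equation}
Moreover, $u \mapsto U$ extends to an isomorphism from $\mH_a$ onto $\dot H^s(\bR^n)$, the space of real tempered distributions for which $\hU$ is locally integrable and the last integral is finite.
If $a=0$, then the second equality in Equation~\eqref{eqn:flat-norm} holds for smooth $u$ vanishing near $p$.
For all $0\leq a<n$, the smooth functions which vanish near a given finite set are dense in $H^{n/2-a}(S^n)$.
Equation~\eqref{eqn:norm} shows that the pairing $\fint uv$ identifies $\mH_{n-a}$ isometrically with the dual of $\mH_a$.

A multilinear differential operator $D \colon \mE[-a_2]\otimes\dotsm\otimes\mE[-a_r]\to\mE[a_1-n]$ is a \defn{conformally covariant polydifferential operator} of \defn{rank} $r$ on $S^n$ if it commutes with $\Conf(S^n)$.
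Equivalently, its \defn{Dirichlet form}
\begin{equation*}
 \kD(u_1,\dotsc,u_r) := \fint_{S^n} u_1D(u_2\otimes\dotsm\otimes u_r)
\end{equation*}
is invariant.
Every natural conformally covariant operator in the sense of~\cite{CaseCieslak2025} restricts to such an operator on the sphere.

Suppose that $\sum a_j=n-2k$.
Invariance under translations and dilations implies that $D$ acts on flat representatives with constant coefficients and is homogeneous of total order $2k$.
Hence there is a real homogeneous polynomial $\sigma$ of degree $2k$ on
\begin{equation*}
 \Sigma := \left\{ \xi=(\xi_1,\dotsc,\xi_r) \in (\bR^n)^r : \xi_1+\dotsm+\xi_r=0 \right\} ,
\end{equation*}
called the \defn{symbol} of $D$, such that
\begin{equation}
 \label{eqn:fourier}
 \kD(u_1,\dotsc,u_r) = \int_\Sigma \sigma(\xi) \prod_{j=1}^r \hU_j(\xi_j) \, d\mu
\end{equation}
for smooth $u_j$ vanishing near $p$.
Here $d\mu := \lv S^n\rv^{-1}(2\pi)^{-(r-1)n}d\xi_2\dotsm d\xi_r$, a measure which is invariant under permutations of the $\xi_j$.
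Since any two charts differ by an isometry of $S^n$, the symbol does not depend on the chart.
If $D\neq0$ and $\sigma\geq0$, then $\sigma>0$ almost everywhere.

We also need the compactness of stabilizers:

\begin{lemma}
 \label{stabilizer}
 Let $0<a<n$ and let $u \in \mH_a$ be nonzero.
 Then the stabilizer of $u$ in $\Conf(S^n)$ is conjugate to a subgroup of $O(n+1)$.
\end{lemma}

\begin{proof}
 The stabilizer is closed.
 If it is not compact, then the Cartan decomposition shows that it contains elements $\Phi_i=O_i\delta_{t_i}O_i'$ with $O_i,O_i'\in O(n+1)$ and $t_i\to\infty$.
 We may assume that $O_i$ and $O_i'$ converge.
 Note that $\langle v\cdot\delta_t,w\rangle_a\to0$ as $t\to\infty$ for all $v,w\in\mH_a$.
 Indeed, by density it suffices to check this when $\hV$ and $\widehat W$ have compact support in $\bR^n\setminus\{0\}$, and then the inner product is eventually zero.
 Thus $\lV u\rV_a^2=\langle u\cdot\Phi_i,u\rangle_a\to0$, a contradiction.
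 Finally, every compact group of hyperbolic isometries has a fixed point.
\end{proof}

\section{The sharp inequality}
\label{sec:main}

In this section we prove \cref{main}.
We first establish a refined estimate for $\kD$, then use it to produce extremals, and finally determine their symmetries.
Throughout, $D$ satisfies the hypotheses of \cref{main}, and $C$ denotes a constant which is allowed to change from line to line.
Note that $0<a_j<n$ for each $j$.

Given a measurable function $F\geq0$ on $\bR^n$ and numbers $a>0$ and $\rho\geq0$, set
\begin{equation*}
 \lv F\rv_a^2 := \int_{\bR^n} \lv\xi\rv^{n-2a}F^2\,d\xi , \qquad M_a^\rho(F) := \sup_{R>\rho} R^{-a}\int_{\lv\xi\rv\leq R} F\,d\xi .
\end{equation*}
The Cauchy--Schwarz inequality yields $M_a^0(F)\leq C\lv F\rv_a$.
For $i\neq l$, let $\Sigma_{il}^\rho$ be the set of $\xi\in\Sigma$ such that $\lv\xi_i\rv$ and $\lv\xi_l\rv$ both exceed $\rho$ and are both at least $\lv\xi_j\rv$ for all $j\neq i,l$.
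The sets $\Sigma_{il}^0$ cover $\Sigma\setminus\{0\}$.

\begin{lemma}
 \label{estimate}
 If $F_1,\dotsc,F_r\geq0$ are measurable, then
 \begin{equation*}
  \int_{\Sigma_{il}^\rho} \sigma\prod_{j=1}^rF_j(\xi_j)\,d\mu \leq C\lv F_i\rv_{a_i}\lv F_l\rv_{a_l}\prod_{j\neq i,l}M_{a_j}^\rho(F_j) ,
 \end{equation*}
 where $C$ depends only on $D$.
\end{lemma}

\begin{proof}
 We may take $(i,l)=(1,2)$.
 Set $b:=a_3+\dotsm+a_r$.
 On $\Sigma_{12}^\rho$ it holds that $\lv\xi_1\rv\leq(r-1)\lv\xi_2\rv$ and $\lv\xi_2\rv\leq(r-1)\lv\xi_1\rv$.
 Since $2k=n-a_1-a_2-b$, it follows that
 \begin{equation*}
  \sigma \leq C\lv\xi_1\rv^{(n-2a_1-b)/2}\lv\xi_2\rv^{(n-2a_2-b)/2}
 \end{equation*}
 there.
 By the Cauchy--Schwarz inequality, the integral is at most $C(I_1I_2)^{1/2}$, where
 \begin{equation*}
  I_m := \int_{\Sigma_{12}^\rho} \lv\xi_m\rv^{n-2a_m-b}F_m(\xi_m)^2\prod_{j\geq3}F_j(\xi_j)\,d\mu , \qquad m\in\{1,2\} .
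 \end{equation*}
 Use $(\xi_m,\xi_3,\dotsc,\xi_r)$ as coordinates on $\Sigma$, and integrate each $\xi_j$, $j\geq3$, over the ball of radius $\lv\xi_m\rv>\rho$.
 This gives $I_m\leq C\lv F_m\rv_{a_m}^2\prod_{j\geq3}M_{a_j}^\rho(F_j)$.
\end{proof}

By \cref{estimate}, for each chart the right-hand side of Equation~\eqref{eqn:fourier} converges absolutely and defines a bounded form on $\mH_{a_1}\times\dotsm\times\mH_{a_r}$.
The forms defined by charts at $p$ and at $q$ agree on smooth functions vanishing near $p$ and $q$, and hence they are equal.
Using a partition of unity, we can expand the value of a multilinear form on a smooth tuple as a sum of its values on tuples whose supports omit a common point.
Therefore this bounded form extends $\kD$.
We denote it again by $\kD$.
It is conformally invariant, and Equation~\eqref{eqn:fourier} holds for all $u_j\in\mH_{a_j}$ in every chart.

Let $S\in(0,\infty)$ be the norm of $\kD$.
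An \defn{extremal} is a tuple $(u_1,\dotsc,u_r)$ with $\lV u_j\rV_{a_j}=1$ for all $j$ and $\lv\kD(u_1,\dotsc,u_r)\rv=S$.

Given a chart and $u\in\mH_a$, the function $\lv\hU\rv$ is even.
Hence it is the Fourier transform of the flat representative of an element $u^\sharp\in\mH_a$.
Equations~\eqref{eqn:flat-norm} and~\eqref{eqn:fourier} and the nonnegativity of $\sigma$ imply that
\begin{equation}
 \label{eqn:sharp}
 \lV u^\sharp\rV_a=\lV u\rV_a , \qquad \lv\kD(u_1,\dotsc,u_r)\rv\leq\kD(u_1^\sharp,\dotsc,u_r^\sharp) .
\end{equation}

Our existence proof follows the scheme of Lieb~\cite{Lieb1983} and Lions~\cite{Lions1985}.
The necessary splitting of $\kD$ comes from the following weak continuity property:

\begin{lemma}
 \label{weak}
 For each $j$, let $(v_j^\nu)_{\nu\geq1}$ be a bounded sequence in $\mH_{a_j}$.
 Suppose that one of these sequences is constant and another converges weakly to zero.
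 Then $\kD(v_1^\nu,\dotsc,v_r^\nu)\to0$.
\end{lemma}

\begin{proof}
 After relabeling, $v_1^\nu=v_1$ and $v_2^\nu\rightharpoonup0$.
 Fix a chart.
 Since $\kD$ is bounded, we may assume that $\hV_1$ is smooth and supported in a ball $\{\lv\xi\rv\leq R_0\}$.
 Let $\rho>R_0$ and set $B:=\{\lv\xi\rv\leq(r-1)\rho\}\subset\bR^n$.

 If $\xi\in\Sigma\setminus B^r$ and $\hV_1(\xi_1)\neq0$, then $\xi\in\Sigma_{il}^\rho$ for some $i,l\neq1$.
 Since $M_{a_1}^\rho(\lv\hV_1\rv)\leq\rho^{-a_1}\lV\hV_1\rV_{L^1}$, \cref{estimate} shows that $\Sigma\setminus B^r$ contributes at most $C\rho^{-a_1}$ to the integral~\eqref{eqn:fourier}, with $C$ independent of $\nu$ and $\rho$.

 The contribution of $\Sigma\cap B^r$ is a constant multiple of $\int_B\hV_2^\nu\,\Theta^\nu\,d\xi_2$, where
 \begin{equation*}
  \Theta^\nu(\xi_2) := \int_{B^{r-2}} \sigma(\xi)\,\hV_1(-\xi_2-\dotsm-\xi_r)\prod_{j\geq3}\hV_j^\nu(\xi_j)\,d\xi_3\dotsm d\xi_r .
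 \end{equation*}
 The functions $\hV_j^\nu$ are bounded in $L^1(B)$, so the $\Theta^\nu$ are bounded in $C^1(B)$.
 As $a_2>0$, they are therefore precompact in $L^2(B;\lv\xi\rv^{2a_2-n}d\xi)$.
 Since $\hV_2^\nu\rightharpoonup0$ in $L^2(B;\lv\xi\rv^{n-2a_2}d\xi)$, this contribution tends to zero.
 Now let $\rho\to\infty$.
\end{proof}

\begin{lemma}
 \label{existence}
 There is an extremal.
\end{lemma}

\begin{proof}
 Fix a chart.
 By~\eqref{eqn:sharp}, there are unit vectors $u_j^\nu\in\mH_{a_j}$ such that $\hU_j^\nu\geq0$ and $\kD(u_1^\nu,\dotsc,u_r^\nu)\to S$.
 Since $r\geq3$, \cref{estimate} provides an index $m$ and a constant $c>0$ such that $M_{a_m}^0(\hU_m^\nu)>c$ along a subsequence.
 For each $\nu$, apply a single dilation to the whole tuple so that
 \begin{equation*}
  \int_{\lv\xi\rv\leq1}\hU_m^\nu\,d\xi\geq c .
 \end{equation*}
 The left-hand side is a bounded linear functional on $\mH_{a_m}$.
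 After passing to a further subsequence, we thus have $u_j^\nu\rightharpoonup u_j$ for each $j$, with $u_m\neq0$.

 Set $v_j^\nu:=u_j^\nu-u_j$ and $x_j:=\lV u_j\rV_{a_j}$.
 Then $\lV v_j^\nu\rV_{a_j}\to y_j:=(1-x_j^2)^{1/2}$.
 Multilinearity and \cref{weak} yield
 \begin{equation}
  \label{eqn:splitting}
  S = \kD(u_1,\dotsc,u_r)+\lim_{\nu\to\infty}\kD(v_1^\nu,\dotsc,v_r^\nu) .
 \end{equation}
 Combining this with H\"older's inequality gives
 \begin{equation*}
  1 \leq \prod_jx_j+\prod_jy_j \leq \prod_j(x_j^r+y_j^r)^{1/r} .
 \end{equation*}
 Since $r>2$, each factor on the right is at most one, with equality only if $x_j\in\{0,1\}$.
 Hence $x_m=1$ and $y_m=0$.
 The limit in Equation~\eqref{eqn:splitting} is then zero, and so $(u_1,\dotsc,u_r)$ is an extremal.
\end{proof}

We now analyze the case of equality in~\eqref{eqn:sharp} (cf.\ \cite{LenzmannSok2021,BugieraLenzmannSok2022}).

\begin{lemma}
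 \label{even}
 Let $(u_1,\dotsc,u_r)$ be an extremal.
 In each chart there is a point reflection which fixes every $u_j$.
\end{lemma}

\begin{proof}
 By~\eqref{eqn:sharp}, the tuple $(u_1^\sharp,\dotsc,u_r^\sharp)$ is also an extremal.
 Set $F_j:=\lv\hU_j\rv$.
 The set $E_j:=\{F_j>0\}$ is symmetric and has positive measure.
 Let $\chi_j$ be its indicator function.

 We first show that $\chi_j=1$ almost everywhere.
 The linear functional obtained from $\kD(u_1^\sharp,\dotsc,u_r^\sharp)$ by varying the $j$-th argument attains its norm at $u_j^\sharp$.
 It therefore vanishes on the orthogonal complement of $u_j^\sharp$.
 This complement contains the element whose Fourier transform is the indicator function of $\{\lv\xi\rv\leq R\}\setminus E_j$, for each $R$.
 Since $\sigma>0$ almost everywhere, we deduce that for almost every $\xi\in\Sigma$,
 \begin{equation*}
  \text{$\xi_i\in E_i$ for all $i\neq j$} \quad\Longrightarrow\quad \xi_j\in E_j .
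 \end{equation*}
 Apply this with $j=1$ and $j=2$, and fix generic points $\xi_i\in E_i$ for $i\geq4$.
 Then for almost every $\xi_3\in E_3$ it holds that
 \begin{equation*}
  \chi_1(-\xi_2-\xi_3-\dotsm-\xi_r)=\chi_2(\xi_2) \quad\text{for almost every $\xi_2\in\bR^n$} .
 \end{equation*}
 Hence $\chi_1$ is invariant, up to null sets, under translation by the difference of any two such values of $\xi_3$.
 By Steinhaus' theorem, these differences fill a neighborhood of the origin.
 Thus $\chi_1$ is invariant under all translations, and so $\chi_1=1$ almost everywhere.
 The other indices are handled in the same way.

 The phases $e_j:=\hU_j/F_j$ are therefore defined almost everywhere.
 Since equality holds in~\eqref{eqn:sharp}, the product $\prod_je_j(\xi_j)$ is almost everywhere constant on $\Sigma$.
 Again fixing generic $\xi_i$ for $i\geq4$, we find that $e_1(\xi_1)e_2(\xi_2)$ agrees almost everywhere with a function of $\xi_1+\xi_2$.
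 Let $\check e_j$ be the inverse Fourier transform of the bounded function $e_j$.
 Then $\check e_1\otimes\check e_2$ is supported on the diagonal of $\bR^n\times\bR^n$.
 Its support is the product of the nonempty supports of $\check e_1$ and $\check e_2$, so both of these equal a single point $x_0$.
 Consequently $e_1$ and $e_2$ are polynomial multiples of $e^{-ix_0\cdot\xi}$, and the polynomials are constant because they are bounded.

 Repeating this for each pair $(1,j)$ shows that $\hU_j=c_je^{-ix_0\cdot\xi}F_j$ for all $j$ and some constants $c_j$.
 As $F_j$ is even, $U_j$ is invariant under $x\mapsto2x_0-x$.
\end{proof}

\begin{proof}[Proof of \cref{main}]
 Let $(u_1,\dotsc,u_r)$ be an extremal, and let $K\subset\Conf(S^n)$ be the subgroup fixing every $u_j$.
 The set of extremals is conformally invariant.
 By \cref{stabilizer}, after applying a M\"obius transformation we may assume that $K\subseteq O(n+1)$.

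 Let $p\in S^n$.
 \Cref{even}, applied in a chart at $p$, gives an element $R_p\in K$ which fixes $p$ and whose differential at $p$ is minus the identity.
 Since $R_p$ is orthogonal,
 \begin{equation*}
  R_p(y)=2(p\cdot y)p-y .
 \end{equation*}
 Thus $R_pR_q$ is the product of the reflections in $p^\perp$ and $q^\perp$.
 Such products generate $SO(n+1)$, and so each $u_j$ is constant.

 Together with \cref{existence}, this shows that $S=\lv\kD(1,\dotsc,1)\rv$ and that the extremals are exactly the normalized tuples~\eqref{eqn:bubbles}.
 The flat representative $\Omega^a$ of the constant function is a positive superposition of Gaussians, so it has nonnegative Fourier transform.
 Hence $\kD(1,\dotsc,1)\geq0$.
 Finally, $D(1\otimes\dotsm\otimes1)$ is invariant under $O(n+1)$, and is therefore the constant $\kD(1,\dotsc,1)$.
\end{proof}

\section{Operators with nonnegative symbol}
\label{sec:examples}

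In this section we prove \cref{examples,product}.

The ambient space of $S^n$ is Minkowski space $\bR^{n+1,1}$.
Let $\cQ$ be its quadratic form.
Elements of $\mE[w]$ are the functions on the forward null cone which are homogeneous of degree $w$.
A Lorentz-invariant ambient operator induces a conformally covariant operator on $S^n$ provided it is \defn{tangential};
i.e.\ provided its values on the cone depend only on the values of its arguments on the cone.
For this it suffices that the operator commute with multiplication by $\cQ$ in each argument~\cite[Proposition~2.1]{CaseCieslak2025}.
Recall from~\cite{GJMS1992} that
\begin{equation}
 \label{eqn:commutator}
 [\cDelta^j,\cQ] = -4j\left(\frac n2+w-j\right)\cDelta^{j-1}
\end{equation}
on functions which are homogeneous of degree $w-2$.

Let $n>2k$ and set $s:=\frac{n+2k}{4}$.
Case and Cieslak~\cite[Theorem~1.1 and Equation~(4.1)]{CaseCieslak2025} showed that the operator~\eqref{eqn:rank-4} is tangential on functions of degree $-\frac{n-2k}{4}$ if
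\begin{equation}
 \label{eqn:recurrence}
 \begin{split}
  (s-\alpha_3-1)A_{\alpha+\vec e_3} & = (s-\alpha_4-1)A_{\alpha+\vec e_4} , \\
  (s-\alpha_5-1)A_{\alpha+\vec e_5} & = (s-\alpha_1-1)A_{\alpha+\vec e_1} , \\
  (s-\alpha_3-1)A_{\alpha+\vec e_3} & = (s-\alpha_1-1)A_{\alpha+\vec e_1}-(\alpha_1+\alpha_5-\alpha_3-\alpha_4)A_{\alpha+\vec e_2}
 \end{split}
\end{equation}
whenever $\lv\alpha\rv=k-1$.
Here $\vec e_j$ is the $j$-th standard basis vector.

\begin{proof}[Proof of \cref{examples}]
 Observe that $s-k=\frac{(r-2)(n-2k)}{2r}>0$.
 Hence all of the Gamma factors in Equations~\eqref{eqn:rank-r} and~\eqref{eqn:explicit} are positive.

 We first check that the operator~\eqref{eqn:rank-r} is tangential on functions of degree $-a$.
 Write $A_\alpha:=\prod_j\Gamma(s-\alpha_j)$ and commute $\cQ$ out of the $j$-th argument.
 In the summand indexed by $\alpha$, the operator $\cDelta^{\alpha_j}$ acts on a function of degree $-a$, and $\cDelta^{\alpha_1}$ acts on a function of degree $a-n+2\alpha_1$.
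 By Equation~\eqref{eqn:commutator}, these contribute the factors $-4\alpha_j(s-\alpha_j)$ and $4\alpha_1(s-\alpha_1)$, respectively.
 The term of the commutator indexed by $\beta$, $\lv\beta\rv=k-1$, therefore has coefficient
 \begin{equation*}
  -4k\binom{k-1}{\beta}\Bigl((s-\beta_j-1)A_{\beta+\vec e_j}-(s-\beta_1-1)A_{\beta+\vec e_1}\Bigr)=0 .
 \end{equation*}
 When $r=3$, these coefficients $A_\alpha$ are proportional to those of the Ovsienko--Redou operator~\cite{CaseLinYuan2023}.

 We next compute the symbols.
 Choose linear coordinates $(X^+,X^-,X)$ on $\bR^{n+1,1}$ in which $\cQ=\lv X\rv^2-X^+X^-$.
 The section $X^+=1$ of the null cone is flat $\bR^n$.
 A density of weight $w$ with flat representative $U$ has the extension $(X^+)^wU(X/X^+)$.
 This does not depend on $X^-$, so $\cDelta$ maps it to $(X^+)^{w-2}(\Delta U)(X/X^+)$.
 The class of such extensions is also closed under products.
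 Hence the induced operators act on flat representatives by Equations~\eqref{eqn:rank-r} and~\eqref{eqn:rank-4} with $\cDelta$ replaced by $\Delta$.
 Their symbols are
 \begin{equation*}
  \sum_{\lv\alpha\rv=k}\binom k\alpha A_\alpha\prod_{j=1}^r\lv\xi_j\rv^{2\alpha_j}
 \end{equation*}
 and
 \begin{equation*}
  \sum_{\lv\alpha\rv=k}\binom k\alpha A_\alpha\lv\xi_1\rv^{2\alpha_1}\lv\xi_2+\xi_3\rv^{2\alpha_2}\lv\xi_2\rv^{2\alpha_3}\lv\xi_3\rv^{2\alpha_4}\lv\xi_4\rv^{2\alpha_5} ,
 \end{equation*}
 respectively.
 Both are nonnegative and nonzero.

 It remains to solve the relations~\eqref{eqn:recurrence}.
 The first two are equivalent to the existence of a function $c$ such that
 \begin{equation*}
  A_\alpha=c(\alpha_1+\alpha_5,\alpha_3+\alpha_4)\prod_{j\neq2}\Gamma(s-\alpha_j) .
 \end{equation*}
 The third then becomes
 \begin{equation*}
  c(m+1,m')-c(m,m'+1)=(m-m')c(m,m') , \qquad m+m'\leq k-1 .
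 \end{equation*}
 A solution of this is determined by the $k+1$ numbers $c(0,m')$, $0\leq m'\leq k$.
 Direct substitution shows that $c(m,m')=(z)_m(z)_{m'}$ is a solution for each $z$.
 Since the polynomials $(z)_{m'}$, $0\leq m'\leq k$, are linearly independent, these solutions span a space of dimension $k+1$ as $z$ ranges over $(0,\infty)$.
\end{proof}

\begin{remark}
 The sharp constants for these operators are explicit finite sums.
 If $\tau$ is the time coordinate of $\bR^{n+1,1}$, then the section $\tau=1$ of the cone is $(S^n,g_0)$ and $\cDelta^j\tau^{-b}=(b)_{2j}\tau^{-b-2j}$.
 For example, the operator~\eqref{eqn:rank-4} has
 \begin{equation*}
  D(1\otimes1\otimes1)=\sum_{\lv\alpha\rv=k}\binom k\alpha A_\alpha(3a+2k-2\alpha_1)_{2\alpha_1}(2a+2\alpha_3+2\alpha_4)_{2\alpha_2}\prod_{j=3}^5(a)_{2\alpha_j} .
 \end{equation*}
\end{remark}

\begin{proof}[Proof of \cref{product}]
 Let $a,b>0$ satisfy $a+b<n$.
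 The pointwise product $\mE[-a]\otimes\mE[-b]\to\mE[-a-b]$ is conformally covariant and has symbol $1$.
 Apply \cref{main} with $k=0$ and $(a_1,a_2,a_3)=(n-a-b,a,b)$.
 Since $\mH_{n-a-b}$ is dual to $\mH_{a+b}$, we obtain
 \begin{equation}
  \label{eqn:product}
  \lV uv\rV_{a+b}\leq\lV u\rV_a\lV v\rV_b .
 \end{equation}
 Moreover, if $u,v\neq0$, then equality holds if and only if $u$ and $v$ are multiples of $(1-\zeta\cdot y)^{-a}$ and $(1-\zeta\cdot y)^{-b}$, respectively, for the same $\zeta$.
 Now take $a=n/2-s$ and $b=n/2-t$, and pass to flat representatives using Equation~\eqref{eqn:flat-norm}.
\end{proof}

\begin{remark}
 \label{rk:rollnik}
 Let $V$ be a real potential on $\bR^3$ and set
 \begin{equation*}
  \lV V\rV_R^2:=\iint\frac{V(x)V(x')}{\lv x-x'\rv^2}\,dx\,dx' .
 \end{equation*}
 For $V\geq0$ this is the square of the Rollnik norm, and the Birman--Schwinger bound~\cite{Simon1971} gives $\Delta-V\geq0$ whenever $\lV V\rV_R\leq4\pi$.
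 Note that $\lV\cdot\rV_R$ is a multiple of the $\dot H^{-1/2}$-norm.
 Hence, by the dual form of \cref{product} with $n=3$ and $s=t=1$, the best constant in the inequality $\int VU^2\leq C\lV V\rV_R\int\lv\nabla U\rv^2$ is attained by $V=3(1+\lv x\rv^2)^{-2}$ and $U=(1+\lv x\rv^2)^{-1/2}$.
 These satisfy $\Delta U=VU$ and $\lV V\rV_R=3\pi^2/2$.
 The optimal threshold is therefore $3\pi^2/2$ instead of $4\pi$.
\end{remark}

\section{Total $Q$-curvatures and eigenvalues}
\label{sec:applications}

In this section we prove \cref{q-curvature,spectral}.
In both cases the subcritical statement is a direct consequence of \cref{main}, and the critical statement follows by letting a weight tend to zero.

\begin{proof}[Proof of \cref{q-curvature}]
 For $0<a\leq n/2$, set
 \begin{equation*}
  G(a):=\frac1a\log\lV e^{a\phi}\rV_a .
 \end{equation*}
 Then $G(n/2-k)=\frac{1}{n-2k}\log\mQ_k(g)$.
 If $m\geq2$ is an integer and $ma\leq n/2$, then iterating Inequality~\eqref{eqn:product} gives
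 \begin{equation}
  \label{eqn:monotone}
  G(ma)\leq G(a) ,
 \end{equation}
 with equality if and only if $e^\phi$ is a multiple of some $(1-\zeta\cdot y)^{-1}$;
 i.e.\ if and only if $g$ is round.
 This proves~(i).

 Write $e^{a\phi}=1+a\psi_a$, so that $\psi_a\to\phi$ in $C^\infty(S^n)$ as $a\to0$.
 Equation~\eqref{eqn:norm} yields
 \begin{equation*}
  \lV e^{a\phi}\rV_a^2=\left(1+a\fint\psi_a\right)^2+a\sum_{d\geq1}\frac{(n-a)_d}{(a+1)_{d-1}}\fint(\Pi_d\psi_a)^2 .
 \end{equation*}
 As $a$ decreases to zero, the coefficients in the sum increase to $\frac{\Gamma(d+n)}{(n-1)!\,\Gamma(d)}$.
 These are the eigenvalues of $P_n/(n-1)!$, and so
 \begin{equation*}
  G(0):=\lim_{a\to0}G(a)=\fint\left(\phi+\frac{\phi P_n\phi}{2(n-1)!}\right) .
 \end{equation*}
 By Inequality~\eqref{eqn:monotone}, the sequence $G(2^{-j}a)$ is nondecreasing.
 Hence $G(a)\leq G(0)$, which is~(ii).
 If equality holds, then $G(a)=G(a/2)$, and so $g$ is round.
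 Conversely, if $g$ is round, then the sequence is constant.
\end{proof}

\begin{remark}
 \label{rk:integrality}
 Suppose that $m:=\frac{n-2\ell}{n-2k}>1$ is not an integer and that $\ell\geq2m+\frac12$.
 This is the case, for example, if $(k,\ell)=(4,3)$ and $n\geq16$.
 Set $u_\varepsilon:=\varepsilon+y_1^2$ and $g_\varepsilon:=u_\varepsilon^{4/(n-2k)}g_0$.
 Then $\mQ_k(g_\varepsilon)$ is bounded as $\varepsilon\to0$.
 However, $u_\varepsilon^m$ converges uniformly to $\lv y_1\rv^{2m}$, which is not in $H^\ell(S^n)$.
 Thus $\mQ_\ell(g_\varepsilon)\to\infty$, and \cref{q-curvature}(i) fails even with a larger constant.
\end{remark}

We turn to eigenvalues.
Let $0<a<n/4$ and $s:=n/2-a$.
Equip $\mH_a$ with the inner product $\int uP_{2s}v$, and for $f\in\mH_{n-2a}$ let $T_f$ be the self-adjoint operator which represents the form $\int fuv$.
In particular, $T_1=P_{2s}^{-1}$.
Set
\begin{equation*}
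 dm_a:=(2\pi)^{-n}\lv\xi\rv^{2a-n}d\xi .
\end{equation*}
In a chart, the map $u\mapsto\lv\xi\rv^{2s}\hU$ identifies the complexification of $\mH_a$ with $L^2(m_a)$.
It identifies $T_f$ with the integral operator whose kernel is $F(\xi-\eta)$, where $F$ is the Fourier transform of the flat representative of $f$.
We write $\lV\cdot\rV$ and $\lV\cdot\rV_{\HS}$ for the operator and Hilbert--Schmidt norms.

\begin{lemma}
 \label{hilbert-schmidt}
 Let $0<a<n/4$ and let $f\in\mH_{n-2a}$ be nonzero.
 Then
 \begin{equation*}
  \frac{\lV T_f\rV_{\HS}}{\lV T_f\rV}\geq\frac{\lV T_1\rV_{\HS}}{\lV T_1\rV} ,
 \end{equation*}
 with equality if and only if $f$ is a multiple of $(1-\zeta\cdot y)^{2a-n}$ for some $\zeta$.
\end{lemma}

\begin{proof}
 Since $0<a<n/4$, the convolution of $\lv\xi\rv^{2a-n}$ with itself is a finite multiple of $\lv\xi\rv^{4a-n}$.
 Hence
 \begin{equation*}
  \lV T_f\rV_{\HS}^2=\iint\lv F(\xi-\eta)\rv^2\,dm_a(\xi)\,dm_a(\eta)
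 \end{equation*}
 is a fixed multiple of $\lV f\rV_{n-2a}^2$.
 That is, $\lV T_f\rV_{\HS}=\lV T_1\rV_{\HS}\lV f\rV_{n-2a}$.
 \Cref{main}, applied to the pointwise product with $(a_1,a_2,a_3)=(n-2a,a,a)$, gives $\lV T_f\rV\leq\lV T_1\rV\,\lV f\rV_{n-2a}$.
 As $T_f$ is compact, its norm is attained, and so \cref{main} also gives the case of equality.
\end{proof}

\begin{proof}[Proof of \cref{spectral}]
 If $s<n/2$ and $f=e^{2s\phi}$, then the eigenvalues of $T_f$ are the numbers $\lambda_j^{-1}$.
 Thus~(i) follows from \cref{hilbert-schmidt}.

 Let $s=n/2$ and set $Z(g):=\Vol(g)^{-2}\sum_{j\geq1}\lambda_j^{-2}$.
 Fix a chart at $p$ and write the probability measure $\dvol_g/\Vol(g)$ as $\omega\,dx$.
 Since $g$ is smooth on $S^n$,
 \begin{equation}
  \label{eqn:decay}
  \lv\partial^\beta\omega\rv\leq C_\beta(1+\lv x\rv)^{-2n-\lv\beta\rv}
 \end{equation}
 for each multi-index $\beta$.
 Therefore $F:=\widehat\omega$ is continuous and rapidly decreasing, and $F(0)=1$.
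 Set
 \begin{equation*}
  K(\xi,\eta):=F(\xi-\eta)-F(\xi)F(-\eta) , \qquad K^\sharp(\xi,\eta):=\lv F(\xi-\eta)\rv-\lv F(\xi)\rv\,\lv F(\eta)\rv .
 \end{equation*}
 Note that $\lv K^\sharp\rv\leq\lv K\rv$.

 The numbers $(\Vol(g)\lambda_j)^{-1}$, $j\geq1$, are the eigenvalues of the variance with respect to $\omega\,dx$, regarded as a quadratic form on $H^{n/2}(S^n)/\bR$ with the inner product $\int uP_nv$.
 The map $u\mapsto\lv\xi\rv^n\hU$, initially defined for smooth $u$ vanishing near $p$, identifies the complexification of this Hilbert space with $L^2(m_0)$.
 Under this identification the variance has kernel $K$.
 Hence
 \begin{equation}
  \label{eqn:zeta}
  Z(g)=\iint\lv K\rv^2\,dm_0\,dm_0\geq\iint\lv K^\sharp\rv^2\,dm_0\,dm_0 .
 \end{equation}

 We now bound the last integral from below.
 The function $K$ is the covariance of $e^{-ix\cdot\xi}$ and $e^{-ix\cdot\eta}$, and $\omega$ has a finite first moment because $n\geq2$.
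 Thus
 \begin{equation*}
  \lv K\rv\leq C\min\{1,\lv\xi\rv\}^{1/2}\min\{1,\lv\eta\rv\}^{1/2} .
 \end{equation*}
 Also $\lv K\rv\leq C_N(1+\lv\xi-\eta\rv)^{-N}$ for every $N$.
 The product of these two bounds dominates $\lv K^\sharp\rv^2$, and it is integrable against $\sup_{0\leq a\leq n/8}\lv\xi\rv^{2a-n}\lv\eta\rv^{2a-n}$ when $N$ is large.
 Let $T$ and $L$ be the operators on $L^2(m_a)$ with kernels $\lv F(\xi-\eta)\rv$ and $\lv F(\xi)\rv\,\lv F(\eta)\rv$, respectively.
 By dominated convergence,
 \begin{equation}
  \label{eqn:limit}
  \lim_{a\to0}\lV T-L\rV_{\HS}^2=\iint\lv K^\sharp\rv^2\,dm_0\,dm_0 .
 \end{equation}

 Let $\mu_0\leq\mu_1\leq\dotsm$ be the eigenvalues of $P_{n-2a}$ on $(S^n,g_0)$.
 Since $\lv F\rv$ is even, $T=T_f$ for some $f\in\mH_{n-2a}$.
 Since $L$ has rank one, \cref{hilbert-schmidt} and the Eckart--Young inequality give
 \begin{equation}
  \label{eqn:gap}
  \mu_0^2\lV T\rV^2\sum_{j\geq1}\mu_j^{-2}\leq\lV T\rV_{\HS}^2-\lV T\rV^2\leq\lV T-L\rV_{\HS}^2 .
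 \end{equation}
 As $a\to0$, Equation~\eqref{eqn:limit} shows that $\lV T\rV=\lV L\rV+O(1)$.
 Moreover,
 \begin{equation*}
  \lV L\rV=\int\lv F\rv^2\,dm_a\sim\frac{\lv S^{n-1}\rv}{2a(2\pi)^n} , \qquad \mu_0=\frac{\Gamma(n-a)}{\Gamma(a)}\sim(n-1)!\,a .
 \end{equation*}
 The identity $(n-1)!\,\lv S^{n-1}\rv\,\lv S^n\rv=2(2\pi)^n$ then implies that $\mu_0\lV T\rV\to\lv S^n\rv^{-1}$.
 Each $\mu_j$ tends to the corresponding eigenvalue of $P_n$.
 Applying Fatou's lemma to Inequality~\eqref{eqn:gap}, and using~\eqref{eqn:zeta} and~\eqref{eqn:limit}, we conclude that
 \begin{equation*}
  Z(g_0)\leq\iint\lv K^\sharp\rv^2\,dm_0\,dm_0\leq Z(g) .
 \end{equation*}

 Round metrics give equality because $Z$ is invariant under isometries and rescalings.
 Conversely, suppose that $Z(g)=Z(g_0)$.
 Then $\lv K^\sharp\rv=\lv K\rv$ everywhere, by continuity.
 Thus $F(\xi-\eta)$ and $F(\xi)F(-\eta)$ have the same argument for small $\xi$ and $\eta$.
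 The argument of $F$ is therefore additive, and hence linear, near the origin.
 In other words, $e^{ix_0\cdot\xi}F(\xi)$ is real near the origin for some $x_0\in\bR^n$.
 Let $R(x):=2x_0-x$.
 Then the Fourier transform of $\omega-\omega\circ R$ vanishes near the origin.
 By~\eqref{eqn:decay}, it is also smooth away from the origin, and all of its derivatives are rapidly decreasing.
 Hence $\omega-\omega\circ R$ is a Schwartz function.

 Since $g$ is a constant multiple of $\omega^{2/n}dx^2$, and $\omega$ is comparable to $(1+\lv x\rv)^{-2n}$, it follows that $R^\ast g$ and $g$ agree to infinite order at $p$.
 The differential of $R$ at $p$ is minus the identity, so $p$ is a critical point of the scalar curvature of $g$.
 As $p$ was arbitrary, the scalar curvature is constant.
 Therefore $g$ is round;
 this is classical for $n=2$, and is Obata's theorem~\cite{Obata1971} for $n\geq3$.
 This proves~(ii).

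 Finally, if $n=2$, then $P_2^g$ is the Laplacian of $g$, every metric on $S^2$ is isometric to one conformal to $g_0$, and
 \begin{equation*}
  (4\pi)^2Z(g_0)=\sum_{d\geq1}\frac{2d+1}{d^2(d+1)^2}=1 . \qedhere
 \end{equation*}
\end{proof}

\begin{thebibliography}{99}

\bibitem{BahouriCheminDanchin2011}
H.~Bahouri, J.-Y.~Chemin, and R.~Danchin, \emph{Fourier analysis and nonlinear partial differential equations}, Grundlehren Math. Wiss., vol.~343, Springer, 2011.

\bibitem{Beckner1993}
W.~Beckner, \emph{Sharp Sobolev inequalities on the sphere and the Moser--Trudinger inequality}, Ann. of Math. (2) \textbf{138} (1993), 213--242.

\bibitem{Branson1995}
T.~P.~Branson, \emph{Sharp inequalities, the functional determinant, and the complementary series}, Trans. Amer. Math. Soc. \textbf{347} (1995), 3671--3742.

\bibitem{BugieraLenzmannSok2022}
L.~Bugiera, E.~Lenzmann, and J.~Sok, \emph{On symmetry and uniqueness of ground states for linear and nonlinear elliptic PDEs}, SIAM J. Math. Anal. \textbf{54} (2022), 6119--6135.

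\bibitem{CarlenLoss1990}
E.~A.~Carlen and M.~Loss, \emph{Extremals of functionals with competing symmetries}, J. Funct. Anal. \textbf{88} (1990), 437--456.

\bibitem{Case2021}
J.~S.~Case, \emph{The Frank--Lieb approach to sharp Sobolev inequalities}, Commun. Contemp. Math. \textbf{23} (2021), Paper No.~2050015.

\bibitem{Case2026}
J.~S.~Case, \emph{Yamabe problems for formally self-adjoint, conformally covariant, polydifferential operators}, arXiv:2603.14340.

\bibitem{CaseCieslak2025}
J.~S.~Case and O.~Cieslak, \emph{Conformally covariant tridifferential operators via the Fefferman--Graham ambient space}, arXiv preprint, November 2025.

\bibitem{CaseLinYuan2022}
J.~S.~Case, Y.-J.~Lin, and W.~Yuan, \emph{Some constructions of formally self-adjoint conformally covariant polydifferential operators}, Adv. Math. \textbf{401} (2022), Paper No.~108312.

\bibitem{CaseLinYuan2023}
J.~S.~Case, Y.-J.~Lin, and W.~Yuan, \emph{Curved versions of the Ovsienko--Redou operators}, Int. Math. Res. Not. IMRN (2023), no.~19, 16904--16929.

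\bibitem{FrankGeWangWei2026}
R.~L.~Frank, Y.~Ge, G.~Wang, and W.~Wei, \emph{A new sharp Sobolev inequality between the $Q$-curvature and the scalar curvature on Euclidean space}, arXiv:2610.39659.

\bibitem{FrankLieb2012}
R.~L.~Frank and E.~H.~Lieb, \emph{A new, rearrangement-free proof of the sharp Hardy--Littlewood--Sobolev inequality}, Spectral theory, function spaces and inequalities, Oper. Theory Adv. Appl., vol.~219, Birkh\"auser, 2012, pp.~55--67.

\bibitem{GJMS1992}
C.~R.~Graham, R.~Jenne, L.~J.~Mason, and G.~A.~J.~Sparling, \emph{Conformally invariant powers of the Laplacian. I. Existence}, J. London Math. Soc. (2) \textbf{46} (1992), 557--565.

\bibitem{GuanWang2004}
P.~Guan and G.~Wang, \emph{Geometric inequalities on locally conformally flat manifolds}, Duke Math. J. \textbf{124} (2004), 177--212.

\bibitem{Hersch1970}
J.~Hersch, \emph{Quatre propri\'et\'es isop\'erim\'etriques de membranes sph\'eriques homog\`enes}, C. R. Acad. Sci. Paris S\'er. A-B \textbf{270} (1970), A1645--A1648.

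\bibitem{LenzmannSok2021}
E.~Lenzmann and J.~Sok, \emph{A sharp rearrangement principle in Fourier space and symmetry results for PDEs with arbitrary order}, Int. Math. Res. Not. IMRN (2021), no.~19, 15040--15081.

\bibitem{Lieb1983}
E.~H.~Lieb, \emph{Sharp constants in the Hardy--Littlewood--Sobolev and related inequalities}, Ann. of Math. (2) \textbf{118} (1983), 349--374.

\bibitem{Lions1985}
P.-L.~Lions, \emph{The concentration-compactness principle in the calculus of variations. The limit case. I}, Rev. Mat. Iberoamericana \textbf{1} (1985), 145--201.

\bibitem{Morpurgo1996a}
C.~Morpurgo, \emph{The logarithmic Hardy--Littlewood--Sobolev inequality and extremals of zeta functions on $S^n$}, Geom. Funct. Anal. \textbf{6} (1996), 146--171.

\bibitem{Morpurgo1996b}
C.~Morpurgo, \emph{Local extrema of traces of heat kernels on $S^2$}, J. Funct. Anal. \textbf{141} (1996), 335--364.

\bibitem{Obata1971}
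M.~Obata, \emph{The conjectures on conformal transformations of Riemannian manifolds}, J. Differential Geometry \textbf{6} (1971/72), 247--258.

\bibitem{OvsienkoRedou2003}
V.~Ovsienko and P.~Redou, \emph{Generalized transvectants-Rankin--Cohen brackets}, Lett. Math. Phys. \textbf{63} (2003), 19--28.

\bibitem{Simon1971}
B.~Simon, \emph{Quantum mechanics for Hamiltonians defined as quadratic forms}, Princeton University Press, 1971.

\bibitem{Zhang2017}
G.~Zhang, \emph{Tensor products of complementary series of rank one Lie groups}, Sci. China Math. \textbf{60} (2017), 2337--2348.

\end{thebibliography}

\end{document}
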